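# Global weak solutions and unconditional weak–strong uniqueness for the heat-conducting perfect gas in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar Navier–Stokes–Fourier system with gas pressure exactly $\rho\theta$, with no added cold pressure. For all data of finite energy and entropy we construct global solutions that conserve the total energy. If black-body radiation is included, with an arbitrarily small constant, they are weak solutions in the usual sense, and the transport coefficients may be constant. Without radiation, for constant viscosities and a superlinear conductivity, the same holds except that the entropy inequality is relaxed inside the vacuum. In both cases every such solution coincides with the classical solution with the same data, as long as the latter exists. No bound on the density, temperature, velocity or entropy is assumed.

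## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded smooth domain, let $T>0$ be arbitrary, and put $Q=(0,T)\times\Omega$. We consider

$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}\mathbb S,\\
&\partial_te+\operatorname{div}(eu)-\operatorname{div}(\kappa(\theta)\nabla\theta)=\mathbb S:\nabla u-p\operatorname{div}u,
\end{aligned}\tag{1.1}
$$

with $u=0$ and $\partial_n\theta=0$ on $\partial\Omega$. The pressure, internal energy density and entropy density are

$$
p=\rho\theta+\tfrac a3\theta^4,\qquad e=c_v\rho\theta+a\theta^4,\qquad \eta=\rho(c_v\log\theta-\log\rho)+\tfrac{4a}3\theta^3,
$$

where $c_v>0$ and $a\ge0$. The transport laws are

$$
\mathbb S=m(\theta)S_0(\nabla u),\qquad S_0(A)=\mu(A+A^T)+\lambda(\operatorname{tr}A)I,\qquad \kappa(\theta)=\kappa_0(\theta)+\kappa_1\theta^b .
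$$

We assume $\mu>0$ and $\mu+\lambda>0$, which includes the Stokes relation $\lambda=-2\mu/3$. We treat two cases.

* **(P) The pure perfect gas.** Here $a=0$, $m\equiv1$, $\kappa_0$ and $\kappa_1$ are positive constants, and $1<b\le3$.
* **(R) The perfect gas with radiation.** Here $a>0$, $\kappa_1=0$, and $m,\kappa_0\in C^1[0,\infty)$ are bounded below by positive constants, with $|m'|\le C$ and $\kappa_0\le C(1+\theta^3)$. Constant coefficients are allowed.

### Previous results

For the perfect gas, global solutions are classical results in one dimension [12] and near equilibrium [15]. To my knowledge, every existence theorem for general large data in several dimensions, with viscosities independent of the density, adds to $\rho\theta$ a cold pressure that is superlinear in $\rho$:

* Feireisl [7] needs a term $\rho^\gamma$ with $\gamma>d/2$.
* Feireisl and Novotný [9] need growth like $\rho^{5/3}$, together with radiation; see also [8].
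* In the plane, Pokorný and Skříšovský [17] reduce the cold pressure to $\rho$ times a power of $\log(1+\rho)$, again with radiation.

Density-dependent viscosities lead to a different theory [2, 19].

For barotropic flow, the planar isothermal problem was solved by Plotnikov and Weigant [16]; see also Yu [20]. In three dimensions, the Lions–Feireisl threshold $\gamma>3/2$ was recently lowered to $4/3$ by Hong, Peng and Zhu [11], and to $9/8$ by Liu and Zhang [14]. These works have no temperature equation.

Weak–strong uniqueness for the solutions of [9] was proved in [10]. Březina, Feireisl and Novotný [3] extended the principle to dissipative measure-valued solutions. Their unconditional theorem needs a pressure growing like $\rho^{5/3}$, the third law of thermodynamics and a radiation term. For $p=\rho\theta$ they assume a priori that either $\theta$ and $u$, or the specific entropy, are bounded.

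Without a cold pressure, the energy and entropy control $\rho$ only in $L\log L$. They do not exclude concentrations of $\rho\theta$ and $\rho u\otimes u$, and they do not even make the entropy flux $\rho u\log\rho$ integrable.

### Results

Put
$$\Phi(\rho,u,\theta)=\rho\,(1+|u|^2+\theta+|\log\rho|+|\log\theta|)+a\theta^4 .$$
The data satisfy

$$
\rho_0\ge0,\qquad \theta_0>0,\qquad \int_\Omega\rho_0>0,\qquad \Phi(\rho_0,u_0,\theta_0)\in L^1(\Omega).\tag{1.2}
$$

Let $\mathcal B$ be the set of $\beta\in C^1[0,\infty)$ that are constant for large arguments.

**Definition.** A *weak solution* is a triple $(\rho,u,\theta)$, with $\rho\ge0$ and $\theta>0$, that has the following properties.

1. We have $\rho\in C([0,T];L^1)$, $\Phi\in L^\infty_tL^1_x$, $u\in L^1_tW^{1,3/2}_0$ and $\eta u\in L^1(Q)$. The functions $\log\theta$ and $\kappa_1\theta^{b/2}$ belong to $L^2_tH^1_x$.

2. The first two equations of (1.1) hold weakly with their initial data, and so does
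$$\partial_t\beta(\rho)+\operatorname{div}(\beta(\rho)u)=(\beta(\rho)-\rho\beta'(\rho))\operatorname{div}u\qquad(\beta\in\mathcal B).\tag{1.3}$$
Test functions lie in $C^1_c([0,T)\times\Omega)$ for the momentum equation, and in $C_c^1([0,T)\times\overline\Omega)$ otherwise.

3. For a.e. $t$, the energy $\int_\Omega(\frac12\rho|u|^2+e)$ equals its initial value.

4. For $0\le\varphi\in C^1_c([0,T)\times\overline\Omega)$, and with $\vartheta=\theta$ and $d\omega=dt$,
$$
\begin{aligned}
&\int_\Omega\eta_0\varphi(0)+\iint_Q\eta\,(\partial_t\varphi+u\cdot\nabla\varphi)\\
&\quad+\iint_Q\Big[\varphi\,\frac{\mathbb S:\nabla u}{\vartheta}+\kappa_0(\theta)\big(\varphi|\nabla\log\theta|^2-\nabla\log\theta\cdot\nabla\varphi\big)\Big]\\
&\quad+\frac{\kappa_1}{b^2}\iint\Big[4\varphi|\nabla\vartheta^{b/2}|^2-b\,\nabla\vartheta^b\cdot\nabla\varphi\Big]dx\,d\omega\ \le\ 0 .
\end{aligned}\tag{1.4}
$$

This is the notion of solution used in [9], and (1.4) is the usual entropy inequality.

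When $a=0$, the temperature has no meaning where $\rho=0$. We then allow $\log\theta$ and $\theta^b$ to be continued into the vacuum separately. In case (P), a *vacuum-relaxed solution* is defined as above, except that the requirement on $\theta^{b/2}$ is dropped and (1.4) is required for some pair $(\vartheta,\omega)$ such that:

* $d\omega=dt+d\omega_s$, where $\omega_s\ge0$ is a finite singular measure on $[0,T]$;
* $\vartheta\ge0$ and $\vartheta^{b/2}\in L^2(d\omega;H^1)$;
* $\vartheta\ge\theta$ a.e. in $Q$, with equality a.e. on $\{\rho>0\}$;
* $\rho(t)\vartheta(t)=0$ for $\omega_s$-a.e. $t$.

The mass, momentum and energy balances are not relaxed. If $\{\rho(t)=0\}$ is a null set for every $t$, a vacuum-relaxed solution is a weak solution. Below, *solution* means weak solution in case (R) and vacuum-relaxed solution in case (P). In case (P) this includes all weak solutions.

**Theorem 1 (existence).** *In cases (P) and (R), a solution exists on $(0,T)$ for all data satisfying (1.2).*

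A *classical solution* $(R,U,\Theta)$ belongs to $C^1(\overline Q)$, has $\nabla^2U,\nabla^2\Theta\in C(\overline Q)$, and satisfies $R,\Theta>0$ on $\overline Q$. Put $v=u-U$ and $w=\log(\theta/\Theta)$. The relative energy is $E(t)=\int_\Omega\mathcal E\,dx$, where

$$
\mathcal E=\tfrac12\rho|v|^2+\Theta\Big(\rho\log\frac\rho R-\rho+R\Big)+c_v\rho(\theta-\Theta-\Theta w)+a\big(\theta^4-\tfrac43\Theta\theta^3+\tfrac13\Theta^4\big).
$$

The value $E(0)$ is computed from the data.

**Theorem 2 (stability and weak–strong uniqueness).** *In cases (P) and (R), let $(R,U,\Theta)$ be a classical solution on $[0,T]$. There are $E_*,C>0$ such that every solution with $0<E(0)\le E_*$ satisfies*
$$E(t)\le C\,E(0)\exp\big(C\sqrt{|\log E(0)|}\,\big)\qquad\text{for a.e. }t\in(0,T).$$
*If $E(0)=0$, then $(\rho,u,\theta)=(R,U,\Theta)$ a.e. in $Q$.*

I do not treat three dimensions, or constant conductivity when $a=0$. I also do not know whether the relaxation in case (P) can be removed.

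### Method

Section 3 bounds $\iint p\rho^\alpha$ up to the boundary, using only the mass and momentum equations. The argument rests on Serre's compensated integrability [18]. The idea of capping the Hessian of the transport potential, in order to pay for the viscous stress, is in [11]. We use a different, space-time construction.

This bound says little where the gas is cold. Trudinger's inequality controls the cold region outside a small set of times, which yields equi-integrability. That is not enough for the usual commutator proof of Lions's effective flux identity [13]. We prove the identity pointwise for the Young measure instead, using a space-time elliptic operator and Lipschitz truncation as in [5]. Feireisl's argument [7] can then be completed at its endpoint exponent by a variance bound; compare [14] for $\gamma>1$.

Theorem 2 uses the relative energy of [3, 10]. The entropy flux is not controlled by $E$, but the pressure bound permits an argument of Yudovich type.

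## 2. Approximation and basic bounds

For $0<\delta\le1$, the *regularized system* is obtained by the replacements

$$
a\to a+\delta,\qquad m\to m+\delta\theta,\qquad \kappa_0\to\kappa_0+\delta\theta^3,
$$

and by adding $\delta\rho^{5/3}$ to $p$ and $\frac32\delta\rho^{5/3}$ to $e$. Its viscosities are comparable to $1+\theta$ and its conductivity to $1+\theta^3$. We use the standard existence theorem for such fluids.

**Theorem A.** *Let $\delta>0$. If $\rho_0^{\pm1}$, $\theta_0^{\pm1}$ and $u_0$ are bounded, the regularized system has a weak solution on $(0,T)$.*

This is the theory of [8] and [9, Chapter 3]. For $c_v=3/2$ the constitutive laws are those of [9, Theorem 3.1] with $P(Z)=Z+\delta Z^{5/3}$, and the value of $c_v$ plays no role in the construction. The construction in [9] is written in three dimensions and carries over to two, where the Sobolev embeddings are stronger; see [17] for the planar theory.

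The following bounds hold both for these approximations, with $\vartheta=\theta$, and for any solution of the original problem, with $\delta=0$. Constants depend on the data only through a lower bound for the mass and an upper bound for the initial value of $\int(\Phi+\delta\rho^{5/3}+\delta\theta^4)$.

Let $\sigma\ge0$ be the entropy production, that is, the coefficient of $\varphi\,dx\,dt$ in the last two lines of (1.4). Put $N(t)=1+\int_\Omega\sigma$. Subtracting the entropy inequality with $\varphi=\varphi(t)$ from the energy balance gives

$$
\operatorname*{ess\,sup}_t\int_\Omega\big(\Phi+\delta\rho^{5/3}+\delta\theta^4\big)+\int_0^TN\,dt\le C.\tag{2.1}
$$

Let $G_t=\{x:\ B^{-1}\le\rho,\theta\le B\}$. By (2.1), the mass outside $G_t$ is at most $C/\log B$. For a large fixed $B$, the measure of $G_t$ is therefore bounded below, and

$$
\|f\|_{H^1}\le C\big(\|\nabla f\|_2+\|f\|_{L^2(G_t)}\big).\tag{2.2}
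$$

In particular,

$$
\|\log\theta\|_{H^1}^2+\kappa_1\|\vartheta^{b/2}\|_{H^1}^2\le CN(t).\tag{2.3}
$$

Trudinger's inequality states that $\int_\Omega\exp(cf^2/\|f\|_{H^1}^2)\le C$. Together with $\rho g\le\rho\log\rho+e^g$, it gives

$$
\int_\Omega\rho f^2\le C\|f\|_{H^1}^2,\qquad \|e^{|f|}\|_q\le C\exp\big(Cq\|f\|_{H^1}^2\big)\quad(1\le q<\infty).\tag{2.4}
$$

Write $Du$ for the symmetric gradient. Since $S_0(\nabla u):\nabla u\ge c|Du|^2$, the inequalities of Korn and Hölder give

$$
\|u\|_{W^{1,q}}\le C_qN^{1/2}\|\vartheta\|_{q/(2-q)}^{1/2}\qquad(1<q<2).\tag{2.5}
$$

In case (R), $\|\theta\|_4\le C$ and $|mS_0(\nabla u)|\le C(1+\theta)\sigma^{1/2}$. In case (P), $\|\vartheta\|_q\le C_qN^{1/b}$ for all $q<\infty$. In both cases,
$$|\delta\theta S_0(\nabla u)|\le C\delta^{1/4}(\delta\theta^4)^{1/4}\sigma^{1/2},$$
so the artificial stress is $O(\delta^{1/4})$ in $L^{4/3}(Q)$. Hence

$$
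\|u\|_{L^r_tW^{1,3/2}_x}+\|\mathbb S\|_{L^r(Q)}\le C,\tag{2.6}
$$

where $r=4/3$ in case (R) and $r=\min\{4/3,\,2b/(b+1)\}>1$ in case (P).

## 3. The pressure estimate

In this section $z=(t,x)\in\mathbb R^3$. A prime denotes the spatial part of a vector, or the spatial $2\times2$ block of a matrix. The orthogonal projection onto the spatial variables is $\Pi$.

**Lemma 3.** *Let $B_0\subset\mathbb R^3$ be an open ball, $0\le f\in C_c^\infty(\mathbb R^3)$ and $\Lambda\ge1$. There is $Z\in C^1(B_0;\mathbb R^3)$ such that $|Z|\le1$, the matrix $\nabla_zZ$ is symmetric and positive definite, and $(\nabla_zZ)'\le\Lambda I$. Moreover, at every point,*
$$\operatorname{tr}(\nabla_zZ)'\ge\frac\Lambda2\qquad\text{or}\qquad\det\nabla_zZ\ge\frac{c(B_0)\,f}{1+\|f\|_1}.$$

*Proof.* Let $B_1$ be the concentric ball whose radius is larger by $2$. Let $\mathcal C$ be the set of convex $1$-Lipschitz functions on $\overline{B_1}$ that vanish at the centre. It is a compact convex subset of $C(\overline{B_1})$.

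For $\psi\in\mathcal C$ define, almost everywhere,
$$X_\psi(z)=z+\Lambda^{-1}\Pi\nabla\psi(z).$$
This map preserves $t$. By convexity, it does not decrease distances within a time slice. Therefore $\int_{B_1}f\circ X_\psi\le\|f\|_1$.

By Brenier's theorem [1], there is a unique $\tilde\psi\in\mathcal C$ whose gradient transports the probability density proportional to $1+f\circ X_\psi$ on $B_1$ to the uniform probability on the unit ball.

The map $\psi\mapsto\tilde\psi$ is continuous. Indeed, if $\psi_j\to\psi$ uniformly, the gradients converge a.e., so the source densities converge in $L^1$. The gradient of any uniform limit of the $\tilde\psi_j$ then transports the limiting density to the same target, and uniqueness identifies that limit. Schauder's theorem gives a fixed point $\psi$.

Both densities are bounded above and below, and the target is convex. Caffarelli's theorem [4] gives $\psi\in C^{1,\gamma}_{\rm loc}$ for some $\gamma>0$. The source density is then locally Hölder continuous, so the same theorem gives $\psi\in C^2(B_1)$. With $H=\nabla^2\psi$ and $X=X_\psi$, we have
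$$\det H\ge\frac{c\,(1+f\circ X)}{1+\|f\|_1}.$$

The map $X$ is injective, with Jacobian $\det(I+H'/\Lambda)\ge1$. Its image contains $B_0$: for $y\in B_0$, apply Brouwer's theorem to $z\mapsto y-\Lambda^{-1}\Pi\nabla\psi(z)$ on the closed unit ball about $y$.

Set $Z=\nabla\psi\circ X^{-1}$. Then
$$\nabla_zZ=(H^{-1}+\Pi/\Lambda)^{-1},\qquad(\nabla_zZ)'=H'(I+H'/\Lambda)^{-1}\le\Lambda I .$$
If $H'$ has an eigenvalue at least $\Lambda$, the first alternative holds. Otherwise $\det\nabla_zZ\ge\frac14\det H$, and the second holds. ∎

**Proposition 4.** *Let $\rho,p\ge0$, with $\rho+\rho|u|^2+p\in L^\infty_tL^1_x$, and let $\mathbb S\in L^r(Q)$ for some $1<r<\infty$. Suppose that the first two equations of (1.1) hold in $\mathcal D'(Q)$. Then*
$$\iint_Qp\,\rho^\alpha\le C\qquad\text{for }\alpha=\frac{r-1}{6r^2},\tag{3.1}$$
*where $C$ depends only on $Q$, $r$ and the two norms. No relation between $p$, $\mathbb S$ and $(\rho,u)$ is assumed.*

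*Proof.* The matrix
$$\mathbb T=\rho\,(1,u)\otimes(1,u)+p\,\Pi$$
is positive semidefinite, with $\det\mathbb T=\rho p^2$. The two equations say that $\operatorname{div}_z\mathbb T=(0,\operatorname{div}\mathbb S)$. Let $d(x)=\operatorname{dist}(x,\partial\Omega)$ and let $h>0$ be small.

*Interior.* Take $Z$ from Lemma 3, with $B_0\supset\overline Q$ and $\|f\|_1\le\|p\|_1+1$. We have both
$$\mathbb T:\nabla_zZ\ge p\operatorname{tr}(\nabla_zZ)'\qquad\text{and}\qquad\mathbb T:\nabla_zZ\ge3(\det\mathbb T\,\det\nabla_zZ)^{1/3}.$$
Consequently,
$$\mathbb T:\nabla_zZ\ge c\min\{\Lambda p,(\rho p^2f)^{1/3}\}.$$

Since $\nabla_zZ\ge0$ and $|Z|\le1$, the divergence theorem gives $\|\nabla_zZ\|_{L^1(Q)}\le C$. Interpolation with the upper bound $\Lambda$ gives
$$\|(\nabla_zZ)'\|_{L^{r/(r-1)}(Q)}\le C\Lambda^{1/r}.$$

Test the equations with $\chi_1(t)\chi_2(x)Z$. Here the cutoffs have compact support and values in $[0,1]$, with $\|\partial_t\chi_1\|_{L^1}\le2$, $\chi_2=1$ on $\{d\ge h\}$, and $|\nabla\chi_2|\le C/h$. The terms containing derivatives of the cutoffs are bounded by $C/h$. Let $\chi_1\uparrow1$, and let $f\to p1_Q$ in $L^1$ and a.e. Fatou's lemma gives

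$$
\iint_{\{d\ge h\}}p\min\{\Lambda,\rho^{1/3}\}\le C\big(h^{-1}+\Lambda^{1/r}\big).\tag{3.2}
$$

*Boundary layer.* All fluxes are integrable, so the momentum equation can be tested with Lipschitz fields that vanish on $\partial\Omega$. Choose $n\in C^1(\overline\Omega;\mathbb R^2)$ equal to $\nabla d$ near $\partial\Omega$, and use $\chi_1(t)\min\{d,h\}\,n$. The gradient of $\min\{d,h\}\,n$ is $1_{\{d<h\}}n\otimes n+O(h)$. Since $\rho(u\cdot n)^2\ge0$, we obtain

$$
\iint_{\{d<h\}}p\le Ch^{1-1/r}.\tag{3.3}
$$

For large $M$, take $\Lambda=M^{1/3}$ and $h=\Lambda^{-1/r}$. Then (3.2) and (3.3) give $\iint_{\{\rho>M\}}p\le CM^{-2\alpha}$. Summing over dyadic $M$ proves (3.1). ∎

By (2.1) and (2.6), Proposition 4 applies to all solutions, and uniformly to the approximations. Since $p\ge\rho\theta$, at each point one of the following holds:

$$
\underbrace{\rho^{1+\alpha/2}\le p\rho^\alpha}_{\text{warm}}\qquad\text{or}\qquad\underbrace{\rho\le\theta^{-2/\alpha}}_{\text{cold}}.\tag{3.4}
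$$

## 4. Proof of Theorem 1

Set $\delta_n=n^{-5}$ and
$$\rho_{0n}=\min\{\rho_0,n\}+n^{-3},\qquad u_{0n}=u_01_{\{|u_0|\le n\}},\qquad\theta_{0n}=\min\{n,\max\{\theta_0,1/n\}\}.$$
The regularized initial densities of mass, momentum, energy and entropy converge in $L^1$ to those of the data. Let $(\rho_n,u_n,\theta_n)$ be given by Theorem A, and let $p_n,\eta_n,\mathbb S_n$ be the regularized pressure, entropy and stress. We pass to subsequences without relabelling.

### Step 1. Equi-integrability

The function $\tilde N_n=N_n+\int_\Omega p_n\rho_n^\alpha$ is bounded in $L^1(0,T)$.

Fix $L$ and consider the times at which $\tilde N_n\le L$. By (2.3)–(2.5), the functions $\theta_n$, $\theta_n^{-1}$ and $u_n$ are bounded in $L^q(\Omega)$ by $C(L,q)$, for every $q<\infty$. By (3.4), $\rho_n$ is bounded in $L^{1+\alpha/2}(\Omega)$. Hence, at these times,

$$
\Phi(\rho_n,u_n,\theta_n),\qquad\delta_n\theta_n^4,\qquad\eta_nu_n\tag{4.1}
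$$

are bounded in $L^{1+\alpha/4}(\Omega)$ by $C(L)$. The remaining times have measure at most $C/L$.

To prove that the sequences (4.1) are equi-integrable on $Q$, it therefore suffices to bound them in $L^r_tL^1_x$. For the first two this follows from (2.1). For the third, (3.4) and (2.4) give
$$\int_\Omega\rho_n(\log^2\rho_n+\log^2\theta_n)\le C\tilde N_n,$$
and so
$$\|\eta_nu_n\|_{L^1(\Omega)}\le C\tilde N_n^{1/2}+C\|u_n\|_4 .$$
The right side is bounded in $L^r(0,T)$ by (2.6).

The artificial terms in the pressure, energy, entropy and fluxes tend to zero in $L^1(Q)$. First,
$$\iint\delta_n\rho_n^{5/3}\le C\delta_nM^{5/3}+CM^{-\alpha}\qquad\text{for every }M.$$
Next, $\delta_n\theta_n^4$ is equi-integrable and tends to zero in measure. The term $\delta_n\theta_n^3(1+|u_n|)$ is $O(\delta_n^{1/4})$ in $L^1$. The artificial entropy flux due to conduction is at most $(\delta_n\theta_n^3\sigma_n)^{1/2}$. The artificial stress was treated in Section 2.

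### Step 2. Velocity and temperature outside the vacuum

Let $(\rho_n,u_n,\log\theta_n,\nabla u_n)$ generate a Young measure. At a.e. point of $Q$, regard this measure as the law of a random variable $(\hat\rho,\hat u,\log\hat\theta,\hat A)$, with expectation $\langle\cdot\rangle$. Weak limits of equi-integrable continuous functions of the sequence are the corresponding expectations. Define
$$\rho=\langle\hat\rho\rangle,\qquad u=\langle\hat u\rangle,\qquad\log\theta=\langle\log\hat\theta\rangle,\qquad\hat d=\operatorname{tr}\hat A .$$
On $\{\rho=0\}$ we have $\hat\rho=0$.

We use a standard product rule. Suppose that:

* $f_n\rightharpoonup f$ is equi-integrable and bounded in $L^\infty_tL^1_x$;
* $\int f_n\phi\,dx$ is bounded in $BV(0,T)$ for each $\phi\in C_c^\infty(\Omega)$;
* $g_n\rightharpoonup g$ weakly-$*$ in $L^\infty$, and $\nabla g_n$ is bounded in $L^1(Q)$.

Then $f_ng_n\rightharpoonup fg$. Indeed, replacing $g_n$ by a spatial mollification causes an error that is uniformly small, by equi-integrability. After moving the mollifier to the other factor, that factor converges strongly by Helly's theorem.

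Take $g_n=g(u_n,\log\theta_n)$ with $g\in C_c^1(\mathbb R^3)$. The choice $f_n=\beta(\rho_n)$, $\beta\in\mathcal B$, shows that $\hat\rho$ is independent of $(\hat u,\hat\theta)$.

We may also take $f_n=\rho_nu_n$ and $f_n=\eta_n$. For the latter, if $\phi\ge0$, then $\int\eta_n\phi\,dx$ is bounded, and its time derivative is bounded below by a sequence bounded in $L^1$. This gives the $BV$ bound.

By independence, these two choices show that
$$\rho\hat u\qquad\text{and}\qquad c_v\rho\log\hat\theta+\tfrac{4a}3\hat\theta^3$$
are uncorrelated with every $g(\hat u,\log\hat\theta)$. They are therefore deterministic. Thus

$$
\hat u=u\ \text{ and }\ \hat\theta=\theta\ \text{ on }\{\rho>0\};\qquad\hat\theta=\theta\ \text{ on all of }Q\text{ in case (R)}.\tag{4.2}
$$

Passing to the limit in (1.3) also gives

$$
\partial_t\langle\beta(\hat\rho)\rangle+\operatorname{div}(\langle\beta(\hat\rho)\rangle u)=\big\langle(\beta(\hat\rho)-\hat\rho\beta'(\hat\rho))\,\hat d\,\big\rangle,\tag{4.3}
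$$

with initial value $\beta(\rho_0)$.

### Step 3. The effective viscous flux

Put $\nu=(2\mu+\lambda)m(\theta)$. We claim that, for every $\beta\in\mathcal B$,

$$
\theta\operatorname{Cov}(\hat\rho,\beta(\hat\rho))=\nu\operatorname{Cov}(\hat d,\beta(\hat\rho))\qquad\text{a.e. in }Q.\tag{4.4}
$$

This is trivial on $\{\rho=0\}$. We may assume $\beta(0)=0$.

*The test function.* Fix $\chi\in C_c^\infty(Q)$ and extend
$$f_n=\chi\big(\beta(\rho_n)-\langle\beta(\hat\rho)\rangle\big)$$
and $u$ by zero to $\mathbb R^3$. The sequence $f_n$ is bounded and tends weakly to zero. By (1.3) and (4.3),

$$
\partial_tf_n+\operatorname{div}(f_nu)=\operatorname{div}j_n+g_n,\qquad j_n=-\chi\beta(\rho_n)(u_n-u),\tag{4.5}
$$

where $g_n\rightharpoonup0$ in $L^r$. The sequence $j_n$ is bounded in $L^r$ and tends to zero in measure, by (4.2) and $\beta(0)=0$. Hence $j_n\to0$ in $L^q$ for $q<r$.

For $0<\varepsilon<1$ define, on $\mathbb R^3$,
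$$\mathcal L=(\Delta_x+\varepsilon^2\partial_t^2-1)^{-1},\qquad\psi_n=\nabla_x\mathcal Lf_n,\qquad\xi_n=\varepsilon^2\partial_t^2\mathcal Lf_n .$$
For fixed $\varepsilon$, the sequence $\psi_n$ is bounded in $W^{1,q}(\mathbb R^3)$ for all $1<q<\infty$. Both $\psi_n$ and $\mathcal Lf_n$ tend to zero locally uniformly, and
$$\operatorname{div}\psi_n=f_n+\mathcal Lf_n-\xi_n .$$

Rescaling time shows that $\varepsilon^2\partial_t^2\mathcal L$, $\varepsilon\partial_t\nabla\mathcal L$ and $\varepsilon\partial_t\mathcal L$ are bounded on $L^q$, uniformly in $\varepsilon$. Thus $\|\xi_n\|_q\le C_q$, while (4.5) gives $\|\xi_n\|_r\le C\varepsilon$. By interpolation,

$$
\lim_{\varepsilon\to0}\ \sup_n\|\xi_n\|_q=0\qquad(r\le q<\infty).\tag{4.6}
$$

Now keep $\varepsilon$ fixed. By (4.5),
$$(\partial_t+u\cdot\nabla)\psi_n=\nabla\mathcal L(\operatorname{div}j_n+g_n)+\sum_i[u_i,\partial_i\nabla\mathcal L]f_n .$$
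The first term tends to zero in $L^1(Q)$, by the strong convergence of $j_n$ and Rellich's theorem. The commutator is bounded in $L^1(Q)$ by $C\|u\|_r$. If $u$ is replaced by a function in $C_c^\infty(\mathbb R^3)$, the commutator is an operator of order $-1$, and its value on $f_n$ tends to zero strongly. By density,

$$
(\partial_t+u\cdot\nabla)\psi_n\to0\quad\text{in }L^1(Q).\tag{4.7}
$$

Since $\nabla\psi_n$ is symmetric, we also have

$$
S_0(\nabla u_n):\nabla\psi_n-(2\mu+\lambda)\operatorname{div}u_n\operatorname{div}\psi_n=2\mu\operatorname{div}\big(\psi_n\cdot\nabla u_n-\psi_n\operatorname{div}u_n\big).\tag{4.8}
$$

The right side tends to zero in distributions, and both products on the left are equi-integrable.

*Lipschitz truncation.* The field
$$F_n=(\rho_nu_n,\ \rho_nu_n\otimes u_n+p_nI-\mathbb S_n)$$
is equi-integrable and divergence-free in space-time. Let $M_n$ be the Hardy–Littlewood maximal function of $|\nabla_{t,x}\psi_n|$. Enlarge the Young measure to include $\nabla_{t,x}\psi_n$, $\xi_n$ and $M_n$. Call the new variables $\hat\Psi$, $\hat\xi$ and $\hat M$. All their moments are finite a.e., and $\langle\hat\Psi\rangle=0$. Let $\hat F$ be the variable corresponding to $F_n$.

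On $Q\cap\{M_n\le L\}$, the function $\psi_n$ is $CL$-Lipschitz. Extend it to a $CL$-Lipschitz function $\psi_n^L$ with $|\psi_n^L|\le C\sup_Q|\psi_n|$. Then $\psi_n^L\to0$ uniformly, and
$$|\nabla_{t,x}(\psi_n^L-\psi_n)|\le CM_n1_{\{M_n\ge L\}}\quad\text{a.e. in }Q.$$

Testing the momentum equation with $\varphi\psi_n^L$, for $\varphi\in C_c^\infty(Q)$, shows that $F_n:\nabla_{t,x}\psi_n^L\to0$ in distributions. This product is equi-integrable, so its Young measure has mean zero a.e. Therefore
$$|\langle\hat F:\hat\Psi\rangle|\le C\big\langle|\hat F|\,\hat M\,1_{\{\hat M\ge L\}}\big\rangle$$
at a.e. point where $\langle|\hat F|\hat M\rangle<\infty$.

Put $s=\min\{1+\alpha,r\}$. On $\{\rho>0\}$, (3.1) and (4.2) give $\theta\langle\hat\rho^{1+\alpha}\rangle<\infty$. With (2.6), this yields $\langle|\hat F|^s\rangle<\infty$ a.e. on that set. Letting $L\to\infty$, we conclude that
$$\langle\hat F:\hat\Psi\rangle=0\quad\text{a.e. on }\{\rho>0\}.$$

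In this identity, the inertial terms vanish by (4.2) and (4.7). The radiation pressure is deterministic, so it contributes nothing. Using (4.8) and writing $\hat G=\theta\hat\rho-\nu\hat d$, we are left with
$$\chi\operatorname{Cov}(\hat G,\beta(\hat\rho))=\langle\hat G\hat\xi\rangle\quad\text{on }\{\rho>0\}.$$
With $s'=s/(s-1)$, Hölder's inequality gives
$$\Big\|\frac{\chi\operatorname{Cov}(\hat G,\beta(\hat\rho))}{(1+\langle|\hat G|^s\rangle)^{1/s}}\Big\|_{L^{s'}(\{\rho>0\})}\le\sup_n\|\xi_n\|_{s'}.$$
The left side does not depend on $\varepsilon$. By (4.6) it vanishes, which proves (4.4).

### Step 4. Strong convergence of the density

Let $T_1\in\mathcal B$ be concave, with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. Put $T_k(z)=kT_1(z/k)$.

Since $T_k$ and $z-T_k(z)$ are nondecreasing, $\operatorname{Cov}(\hat\rho,T_k(\hat\rho))\ge\operatorname{Var}T_k(\hat\rho)$. By (4.4) and the Cauchy–Schwarz inequality,
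$$\theta^2\operatorname{Var}T_k(\hat\rho)\le\nu^2\langle\hat d^2\rangle .$$
Let $k\to\infty$. Using (4.2) and the bound on the entropy production, we obtain

$$
W:=1_{\{\rho>0\}}(\operatorname{Var}\hat\rho)^{1/2}\langle\hat d^2\rangle^{1/2}\le1_{\{\rho>0\}}\frac\nu\theta\langle\hat d^2\rangle\in L^1(Q).\tag{4.9}
$$

We first show that $(\rho,u)$ satisfies (1.3). The bounded function $z_k=\langle T_k(\hat\rho)\rangle$ solves (4.3), with right side
$$h_k=\big\langle(T_k(\hat\rho)-\hat\rho T_k'(\hat\rho))\hat d\,\big\rangle\in L^1(Q).$$
After extension by zero, the DiPerna–Lions lemma [6] gives $z_k\in C([0,T];L^1)$. It also gives, for $\beta\in\mathcal B$,
$$\partial_t\beta(z_k)+\operatorname{div}(\beta(z_k)u)=(\beta(z_k)-z_k\beta'(z_k))\operatorname{div}u+\beta'(z_k)h_k,$$
with initial value $\beta(T_k(\rho_0))$.

For large $k$, we have $z_k\le k/2$ wherever $\beta'(z_k)\ne0$. At such points,
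$$0\le T_k(\hat\rho)-\hat\rho T_k'(\hat\rho)\le2\,|T_k(\hat\rho)-z_k|\,1_{\{\hat\rho>k\}}.$$
Consequently,
$$|\beta'(z_k)h_k|\le C\,(\operatorname{Var}\hat\rho)^{1/2}\big\langle\hat d^2\,1_{\{\hat\rho>k\}}\big\rangle^{1/2}.$$
This is dominated by $CW$ and tends to zero a.e. Since $z_k\uparrow\rho$, we obtain (1.3).

In particular, $T_k(\rho)\in C([0,T];L^1)$ for every $k$. The uniform $L\log L$ bound then gives $\rho\in C([0,T];L^1)$.

Next, let $L_k(z)=z\int_1^zT_k(y)y^{-2}\,dy$. This function is convex, equals $z\log z$ on $[0,k]$, and satisfies $zL_k'-L_k=T_k$. After subtracting a linear function, it is constant for large $z$. Approximating by shifts $z\mapsto z+1/j$, we may use it in both (1.3) and (4.3).

By (4.4), $\operatorname{Cov}(\hat d,T_k(\hat\rho))\ge0$. Hence, for a.e. $\tau$,
$$
\begin{aligned}
\int_\Omega\big(\langle L_k(\hat\rho)\rangle-L_k(\rho)\big)(\tau)
&=\int_0^\tau\!\!\int_\Omega\big(T_k(\rho)\operatorname{div}u-\langle T_k(\hat\rho)\hat d\,\rangle\big)\\
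&\le\iint_Q|T_k(\rho)-z_k|\,|\operatorname{div}u| .
\end{aligned}
$$
The last integrand is at most $W$ and tends to zero a.e. Fatou's lemma gives $\langle\hat\rho\log\hat\rho\rangle=\rho\log\rho$. By strict convexity, $\hat\rho=\rho$.

Steps 1 and 2 now show that
$$\rho_n,\quad\rho_nu_n,\quad\rho_nu_n\otimes u_n,\quad p_n,\quad e_n,\quad\eta_n$$
converge strongly in $L^1(Q)$ to the corresponding functions of $(\rho,u,\theta)$. Likewise $\eta_nu_n\rightharpoonup\eta u$ and $\mathbb S_n\rightharpoonup\mathbb S$. Thus the mass and momentum equations and the conservation of energy hold. The bounds in the definition follow by lower semicontinuity.

### Step 5. The entropy inequality

We discard the nonnegative artificial entropy production. The $\kappa_0$ terms pass to the limit, or are lower semicontinuous, because $\kappa_0(\theta_n)^{1/2}$ converges strongly in $L^2$ and $\nabla\log\theta_n\rightharpoonup\nabla\log\theta$ in $L^2$.

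For every continuous matrix field $A$,

$$
\frac{m(\theta_n)}{\theta_n}S_0(\nabla u_n):\nabla u_n\ge2S_0(\nabla u_n):A-\frac{\theta_n}{m(\theta_n)}S_0(A):A.\tag{4.10}
$$

In case (R), $\theta_n\to\theta$ in $L^1$. Integrate (4.10) against $\varphi$, pass to the limit and take the supremum over $A$. This proves (1.4) with $\vartheta=\theta$.

In case (P), (2.3) shows that $k_n=\theta_n^b$ is bounded in $L^1(0,T;X)$, where $X=W^{1,3/2}(\Omega)$. Since $X$ is reflexive, $k_n\,dt$ converges weakly-$*$ in the dual of $C([0,T];X^*)$ to a measure $k\,d\omega$. Here $d\omega=dt+d\omega_s$ with $\omega_s$ singular, and $0\le k\in L^1(d\omega;X)$. Set $\vartheta=k^{1/b}$.

The flux $\nabla k_n\,dt$ converges to $\nabla\vartheta^b\,d\omega$. For continuous vector fields $\xi$,
$$4|\nabla\sqrt{k_n}|^2\ge2\nabla k_n\cdot\xi-k_n|\xi|^2 .$$
Passing to the limit and taking the supremum over $\xi$ gives $\vartheta^{b/2}\in L^2(d\omega;H^1)$, and the required lower semicontinuity.

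Since $b>1$, we have $\theta_n\rightharpoonup\langle\hat\theta\rangle$ in $L^b$. By Jensen's inequality,
$$\theta\le\langle\hat\theta\rangle\le\langle\hat\theta^b\rangle^{1/b}\le\vartheta\quad\text{a.e.}$$
So (4.10) yields the viscous term of (1.4).

It remains to identify $\vartheta$ outside the vacuum. We have
$$\int_\Omega T_1(\rho_n)\theta_n^b\le C\Big(\int_\Omega\rho_n\theta_n\Big)^{1/2}\Big(\int_\Omega\theta_n^{2b-1}\Big)^{1/2}\le CN_n^{1-1/(2b)} .$$
As in Step 1, $T_1(\rho_n)\theta_n^b$ is therefore equi-integrable. By (4.2), it converges in $L^1(Q)$ to $T_1(\rho)\theta^b$.

On the other hand, (1.3), (2.6) and the Arzelà–Ascoli theorem give $T_1(\rho_n)\to T_1(\rho)$ in $C([0,T];X^*)$. Hence
$$T_1(\rho)\vartheta^b\,dx\,d\omega=T_1(\rho)\theta^b\,dx\,dt .$$
Thus $\vartheta=\theta$ a.e. on $\{\rho>0\}$, and $\rho\vartheta=0$ for $\omega_s$-a.e. $t$. Theorem 1 is proved. ∎

## 5. Proof of Theorem 2

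If $E_*$ is small, the constants in Sections 2 and 3 are uniform over the solutions considered. In particular $E\le C$.

Enlarge $B$ so that $2/B\le R,\Theta\le B/2$, and write $G=G_t$. The formula for $\mathcal E$ gives

$$
\mathcal E\ge c\,(|\rho-R|^2+w^2+|v|^2)\ \text{ on }G,\qquad\mathcal E\ge c\,(1+\Phi)\ \text{ on }G^c.\tag{5.1}
$$

In particular, $|G^c|\le CE$ and $\|\rho-R\|_1\le CE^{1/2}$.

Put $z=\vartheta/\Theta$ and, in case (P), $\zeta=z^{b/2}$. On $G$ we have $z=e^w$. Define

$$
\begin{aligned}
\mathcal D&=\int_\Omega\Big(\frac{m(\theta)}z|Du-zDU|^2+\kappa_0(\theta)|\nabla w|^2+\kappa_1|\nabla\zeta|^2\Big),\\
\mathcal R&=\mathcal E+1_{G^c}\Big(|w|+z+\kappa_1\zeta^2+(1+a\theta^3)|v|+\rho(|w|+|\log\rho|)|v|\Big).
\end{aligned}
$$

Let $c_0>0$ be small, to be fixed below. We first work on an interval $[0,\tau_*]$ on which

$$
\|\rho(t)-R(t)\|_1\le c_0.\tag{5.2}
$$

### Step 1. The relative energy inequality

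We show that, for a.e. $\tau\le\tau_*$,

$$
E(\tau)+c\int_0^\tau\mathcal D\le E(0)+C\int_0^\tau\!\!\int_\Omega\mathcal R.\tag{5.3}
$$

Let $P$, $H$ and $\mathbb S_*$ be the pressure, entropy density and stress of the classical solution. Put $\Gamma=\Theta(c_v+1-c_v\log\Theta+\log R)$. Then
$$\mathcal E=\tfrac12\rho|v|^2+e-\Theta\eta-\Gamma\rho+P,\qquad dP=R\,d\Gamma+H\,d\Theta .$$

Test the momentum equation with $U$, the mass equation with $\frac12|U|^2-\Gamma$, and (1.4) with $\Theta$. Let $J(\tau)$ denote the last two lines of (1.4) with $\varphi=\Theta$, integrated over $[0,\tau]$. Together with the energy balance, we obtain

$$
\begin{aligned}
E(\tau)-E(0)+J(\tau)\le\int_0^\tau\!\!\int_\Omega\Big[&\mathbb S:\nabla U-\rho v\cdot(\partial_t+u\cdot\nabla)U-p\operatorname{div}U\\
&-\eta(\partial_t+u\cdot\nabla)\Theta-\rho(\partial_t+u\cdot\nabla)\Gamma+\partial_tP\Big].
\end{aligned}
$$

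Let a dot denote $\partial_t+U\cdot\nabla$, and set
$$y=\eta-\frac\rho RH=\rho\Big(c_vw-\log\frac\rho R\Big)+\frac{4a}3\Big(\theta^3-\frac\rho R\Theta^3\Big).$$
We use $R\dot U+\nabla P=\operatorname{div}\mathbb S_*$, the formula for $dP$, and $\int\partial_tP=\int(\dot P+P\operatorname{div}U)$. The integrand can then be replaced by

$$
\mathbb S:\nabla U-\frac\rho Rv\cdot\operatorname{div}\mathbb S_*-\rho v\otimes v:\nabla U-y\,v\cdot\nabla\Theta-\Big[y\dot\Theta+\frac{\rho-R}R\dot P+(p-P)\operatorname{div}U\Big].\tag{5.4}
$$

To linearize the bracket, put $\pi=R+\frac{4a}3\Theta^3$ and $c_*=c_vR+4a\Theta^3$. On $G$,
$$y=c_*w-\frac\pi R(\rho-R)+O(\mathcal E),\qquad p-P=\Theta(\rho-R)+\pi\Theta w+O(\mathcal E).$$
The classical solution satisfies
$$\dot P=-R\Theta\operatorname{div}U+\pi\dot\Theta,\qquad c_*\dot\Theta+\pi\Theta\operatorname{div}U=\mathbb S_*:\nabla U+\operatorname{div}(\kappa(\Theta)\nabla\Theta).$$
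Using (5.1) on $G^c$, we find that the bracket in (5.4) equals
$$w\big(\mathbb S_*:\nabla U+\operatorname{div}(\kappa(\Theta)\nabla\Theta)\big)+O(\mathcal R).$$
Also $|\rho-R||v|+\rho|v|^2+|y||v|\le C\mathcal R$. Integration by parts gives

$$
\begin{aligned}
E(\tau)+J(\tau)+\int_0^\tau\!\!\int_\Omega\Big[-\mathbb S:\nabla U-\mathbb S_*:\nabla v+w\,\mathbb S_*:\nabla U&-\kappa(\Theta)\nabla\Theta\cdot\nabla w\Big]\\
&\le E(0)+C\int_0^\tau\!\!\int_\Omega\mathcal R .
\end{aligned}
$$

We now collect the terms on the left.

*Viscous terms.* With $A=\nabla u-z\nabla U$, they sum to
$$\frac{m(\theta)}zS_0(A):A+(m(\theta)-m(\Theta))\,S_0(A):\nabla U-(z-1-w)\,\mathbb S_*:\nabla U .$$
The last term is $O(\mathcal R)$.

*Terms containing $\kappa_0$.* They sum to
$$\Theta\kappa_0(\theta)|\nabla w|^2+(\kappa_0(\theta)-\kappa_0(\Theta))\nabla\Theta\cdot\nabla w .$$
The differences of coefficients vanish in case (P). In case (R) they are absorbed by Young's inequality, because
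$$\frac{z\,(m(\theta)-m(\Theta))^2}{m(\theta)}+\frac{(\kappa_0(\theta)-\kappa_0(\Theta))^2}{\kappa_0(\theta)}\le C\mathcal E .$$

*Terms containing $\kappa_1$.* We have the identity
$$\frac4{b^2}\Theta|\nabla\vartheta^{b/2}|^2-\frac1b\nabla\vartheta^b\cdot\nabla\Theta=\frac4{b^2}\Theta^{1+b}|\nabla\zeta|^2+\frac1b\Theta^b\nabla\Theta\cdot\nabla\zeta^2 .$$
Since $\partial_n\Theta=0$, the part integrated against $dt$ is
$$\kappa_1\int_\Omega\Big[\frac4{b^2}\Theta^{1+b}|\nabla\zeta|^2-\operatorname{div}(\Theta^b\nabla\Theta)\Big(\frac{\zeta^2-1}b-w\Big)\Big].$$
The second integrand is $O(\mathcal R)$.

The part integrated against $d\omega_s$ is at least $c\|\nabla\zeta\|_2^2-C\|\zeta\|_2^2$. At those times $\zeta$ vanishes outside the vacuum, which has measure at most $Bc_0$ by (5.2). The Hölder and Sobolev–Poincaré inequalities give $\|\zeta\|_2^2\le Cc_0^{1/2}\|\nabla\zeta\|_2^2$. So this part is nonnegative for small $c_0$, and (5.3) follows.

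### Step 2. Terms controlled by the dissipation

Put $Y=\mathcal D+E$. By (2.2) and (5.1),
$$\|w\|_{H^1}^2+\kappa_1\|\zeta-1\|_{H^1}^2\le CY .$$
Fix a small $\varepsilon>0$. We show that the integral of each term of $\mathcal R$, except $\rho|\log\rho||v|$, is at most $\varepsilon Y+C_\varepsilon E$.

First, by (2.4),

$$
\int_{G^c}|w|+\int_\Omega\rho|w||v|\le CE^{1/2}Y^{1/2}.\tag{5.5}
$$

Next, $Dv=(Du-zDU)+(z-1)DU$. The Sobolev and Korn inequalities give
$$\|v\|_4\le C\|Dv\|_{4/3}\le C\big(\mathcal D^{1/2}\|z\|_2^{1/2}+\|z-1\|_2\big),$$
while (5.1) gives

$$
\int_{G^c}(1+a\theta^3)|v|\le CE^{3/4}\|v\|_4.\tag{5.6}
$$

*Case (R).* Here $\int_{G^c}z+\|z-1\|_2^2\le CE$. Thus $\|v\|_4\le CY^{1/2}$, and Young's inequality applies to (5.6).

*Case (P).* Put $\ell=\max\{1,2/b\}<2$. Then $|z-1|\le C(|\zeta-1|+|\zeta-1|^\ell)$, so
$$\|v\|_4\le C\big(Y^{1/2}+Y^{1/2+\ell/4}\big).$$
Both exponents lie in $[1/2,1)$ and $E$ is bounded. Young's inequality again applies to (5.6).

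Finally, in case (P) we have $z\le1+\zeta^2$. For large $K$,
$$\int_{G^c}\zeta^2\le C_KE+C\,|\{z>K\}|^{1/2}\|\zeta-1\|_4^2 .$$
Since $\vartheta=\theta$ where $\rho>0$, (2.1) and (5.2) give
$$|\{z>K\}|\le|\{\rho<1/B\}|+C/K\le Bc_0+C/K .$$
Taking $K$ large and $c_0$ small gives the desired bound.

### Step 3. The entropy flux

Let $L\ge1$. On $G^c\cap\{\rho\le1\}$,
$$\rho|\log\rho||v|\le C\sqrt\rho\,|v|\le C\mathcal E .$$
On $G^c\cap\{1<\rho\le e^L\}$,
$$\rho\log\rho\,|v|\le\sqrt L\,(\rho\log\rho+\rho|v|^2)\le C\sqrt L\,\mathcal E .$$

On $G^c\cap\{\rho>e^L\}$ we use (3.4). At cold points, $\log\rho\le C(1+|w|)$, so (5.1) and (5.5) apply. At warm points,
$$\rho\log\rho\,|v|\le\rho|v|^2+\rho\log^2\rho\le2\mathcal E+Ce^{-\alpha L/4}\,p\rho^\alpha .$$
By Proposition 4, the last term has integral at most $Ce^{-\alpha L/4}$ over $Q$.

Choose $\varepsilon$ small enough to absorb $\mathcal D$ in (5.3). This also fixes $c_0$, independently of $L$. We obtain
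$$E(\tau)\le E(0)+Ce^{-\alpha L/4}+C\sqrt L\int_0^\tau E .$$
Gronwall's lemma gives

$$
E(\tau)\le\big(E(0)+Ce^{-\alpha L/4}\big)\,e^{C\sqrt L}\qquad\text{for a.e. }\tau\le\tau_* .\tag{5.7}
$$

If $E(0)>0$, take $L=\frac4\alpha|\log E(0)|$. If $E(0)=0$, let $L\to\infty$. This proves the theorem on $[0,\tau_*]$.

It remains to show that we may take $\tau_*=T$. For small $E_*$, we have $\|\rho-R\|_1\le c_0/2$ at $t=0$. By (5.7) and (5.1), the same bound holds for a.e. $t\le\tau_*$. Since $\rho\in C([0,T];L^1)$, the maximal interval on which (5.2) holds is all of $[0,T]$. Theorem 2 is proved. ∎
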